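\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\CC}{\mathcal C}\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}\newcommand{\RR}{\mathcal R}\newcommand{\NN}{\mathcal N}
\newcommand{\sA}{\mathsf A}\newcommand{\sC}{\mathsf C}\newcommand{\sE}{\mathsf E}
\newcommand{\sQ}{\mathsf Q}\newcommand{\sff}{\mathsf f}\newcommand{\bn}{\mathbf n}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diam}{\operatorname{diam}}\newcommand{\avg}{\operatorname{avg}}
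\newcommand{\vol}{\operatorname{vol}}\newcommand{\eps}{\epsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Hard-core gradient fields]{Gaussian scaling limits for random hives, tethered surfaces and other hard-core gradient fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fields $\phi\colon\Z^d\to\R^m$ chosen uniformly at random subject to the constraint that their differences of order $r$ lie in a given convex set. For all $d\ge2$, all $m,r\ge1$ and every admissible slope, we prove that each infinite-volume limit of the periodic model rescales to a non-degenerate Gaussian field. The result covers random hives with periodic Hessians and the phantom tethered surfaces of Kantor, Kardar and Nelson. The dynamical conductances attached to these models are matrix-valued, and each is either zero or infinite. We homogenize them by way of the field blurred with Gaussian noise. No correlation inequality, maximum principle or reflection positivity is used.
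\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the large-scale fluctuations of random fields that interact only through hard convex constraints. The problem grows out of the study of random walks among dynamical random conductances. For a gradient field with a convex potential $V$, the Helffer--Sj\"ostrand representation \cite{HS} expresses covariances through a walk that crosses an edge $e$ at rate $a_t(e)=V''(\nabla_e\phi_t)$, where $\phi_t$ is the Langevin dynamics. Homogenization of this walk gives a Gaussian scaling limit for the field \cite{NS,GOS}. This application is one reason for the effort to weaken ellipticity assumptions \cite{ACDS,DS,BR}, which in $d=1$ led Biskup \cite{B} to the conditions $\E a_0(e)<\infty$ and $\E a_0(e)^{-1}<\infty$.

A hard constraint violates both conditions, since $a_t(e)$ vanishes away from the wall and is infinite on it. If the field has several components, or the constraint involves higher differences, there is not even a walk, because the conductances become matrices. We show that homogenization takes place all the same.

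We now define the model. Let $d\ge2$ and $m,r\ge1$. For $\phi\colon\Z^d\to\R^m$, let $\nabla^r\phi$ be the collection of all forward differences of order $r$. Let $D$ be a translation-invariant linear operator that sends $\phi$ to a function $D\phi\colon\Z^d\to\R^n$, and let $\OO\subset\R^n$.

\begin{assumption}\label{ass}
\textup{(1)} Each component of $D\phi$ is a finite linear combination of translates of components of $\nabla^r\phi$, and conversely.
\textup{(2)} For each $w\in\R^n$ there is a polynomial $\pi$ of degree at most $r$ with $D\pi\equiv w$.
\textup{(3)} The set $\OO$ is open, convex and non-empty. It is either bounded or a polyhedron containing no line.
\end{assumption}

Fix a slope $u\in\OO$. On the torus $\T:=(\Z/M\Z)^d$ put
\[
\eta_x:=u+D\phi(x),\qquad K:=\Bigl\{\phi\colon\T\to\R^m:\ \sum_x\phi(x)=0,\ \ \eta_x\in\OO\text{ for all }x\Bigr\}.
\]
The set $K$ is convex and bounded, and we sample $\phi$ uniformly from it. Two examples are of particular interest.

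\smallskip\noindent\emph{Hives.} Take $d=2$, $m=1$ and $r=2$, and view $\Z^2$ as the triangular lattice with directions $e_1+e_2+e_3=0$. Let $D=(\nabla_1\nabla_2,\nabla_2\nabla_3,\nabla_3\nabla_1)$ and $\OO=(0,\infty)^3$. If $\pi$ is a quadratic with $D\pi\equiv u$, the constraints are the rhombus inequalities for $\pi+\phi$. Thus $\pi+\phi$ is a uniformly random hive \cite{KT}, or discrete concave function, with periodic Hessian \cite{N}.

\smallskip\noindent\emph{Tethered surfaces.} Take $D=\nabla$ and require $|\phi(x+e_i)-\phi(x)|<1$ for all $x$ and $i$. This is a $d$-dimensional network of strings in $\R^m$ without self-avoidance \cite{KKN}.

\smallskip
We use the following notation.
\begin{enumerate}
\item $\PP$ and $\E$ refer to the model on $\T$, and $\mu_M$ is the law of $\eta$. The family $\{\mu_M\}$ is tight by Lemma~\ref{l:mom}.
\item $\hat h$ is the Fourier transform of $h$.
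\item $D_0(k)$ is the real $n\times m$ matrix, homogeneous of degree $r$, for which the symbol of $D$ equals $i^rD_0(k)+O(|k|^{r+1})$.
\end{enumerate}

\begin{theorem}[Gaussian scaling limit]\label{t:main}
Let Assumption~\ref{ass} hold, let $u\in\OO$, and suppose that $\mu_{M_j}\to\mu$ locally weakly along some sequence $M_j\to\infty$. Then there is a symmetric $n\times n$ matrix $\mathfrak a$, with $\sQ(k):=D_0(k)^T\mathfrak a\,D_0(k)$ positive definite for all $k\ne0$, such that the following holds.
\begin{enumerate}
\item For each $h\in C_c^\infty(\R^d;\R^n)$, under $\mu$ and as $N\to\infty$,
\[
N^{-d/2}\sum_{x\in\Z^d}h(x/N)\cdot(\eta_x-u)\ \Longrightarrow\ \NN\Bigl(0,\int\hat h^*D_0\sQ^{-1}D_0^T\hat h\,\frac{dk}{(2\pi)^d}\Bigr).
\]
\item For each $f\in C^\infty(\R^d/\Z^d;\R^m)$, along $M=M_j$,
\[
M^{-r-d/2}\sum_{x\in\T}f(x/M)\cdot\phi(x)\ \Longrightarrow\ \NN\Bigl(0,\sum_{k\in2\pi\Z^d\smallsetminus\{0\}}\hat f(k)^*\sQ(k)^{-1}\hat f(k)\Bigr).
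\]
\end{enumerate}
\end{theorem}

Gaussian limits for gradient fields were proved for uniformly convex potentials in \cite{NS,GOS}, for $\inf V''>0$ in \cite{AT}, and for a broad class of non-convex potentials in \cite{BCS}. Thoma \cite{Th} treated the uniformly convex membrane model, which is of second order. For other degenerate scalar models, bounds on the fluctuations were obtained in \cite{MiP,MaP,Da,Se}. The closest result for a hard constraint is the recent preprint \cite{OAI}. It proves convergence to the Gaussian free field for real Lipschitz functions on the triangular lattice, a scalar first-order model in $d=2$, and it also handles boundary conditions and level lines.

To our knowledge, no scaling limit was known for hard-core models with $m\ge2$ or $r\ge2$, apart from those that reduce to scalar first-order models. For hives, the literature provides laws of large numbers and large deviations \cite{N,NSh,NST}. For tethered surfaces, Gaussian behavior was predicted in \cite{KKN} from simulations and renormalization arguments.

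\section{Remarks and outline}

We first record what the method gives for the two examples. In both statements, $M$ runs along a sequence as in Theorem~\ref{t:main}.

\begin{theorem}[Hives]\label{t:hive}
For each $u\in(0,\infty)^3$, the piecewise linear interpolation of $x\mapsto M^{-1}\phi(Mx)$ converges in law in $C(\R^2/\Z^2)$. The limit is the centered Gaussian field with covariance $\sum_{k\in2\pi\Z^2\smallsetminus\{0\}}e^{ik\cdot(x-y)}/\sQ(k)$, where $\sQ$ is a positive quartic form.
\end{theorem}

\begin{theorem}[Tethered surfaces]\label{t:teth}
For $u=0$ we have $\sQ(k)=\kappa|k|^2\mathrm{Id}$ with $\kappa\in(0,\infty)$. If $d=2$, then $\phi(0)/\sqrt{\log M}\Rightarrow\NN(0,(2\pi\kappa)^{-1}\mathrm{Id})$, and the squared radius of gyration obeys $\E|\phi(0)|^2\sim\frac m{2\pi\kappa}\log M$.
\end{theorem}

Our first remark is about what is not proved. The form $\sQ$ is determined by $\mu$, but we do not show that $\mu$ is independent of the sequence $M_j$. For scalar nearest-neighbor models, uniqueness of the state of a given slope is due to Sheffield \cite{Sh}, whose cluster swapping is not available here. We also do not identify $\mathfrak a$ with the Hessian of the surface tension, and we do not treat fixed boundary values.

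Our second remark is about the method. We add Gaussian noise of variance $1/t$ to $\phi$. The Hessian of the resulting effective Hamiltonian is a divergence-form operator whose conductances have all moments. Its mean is monotone in $t$, so it is almost constant over some long range of scales. On such a range the effective force plays the part of a corrected flux. Gaussian smoothing of this kind underlies stochastic localization and the Polchinski flow \cite{El,BBD}. The use of a monotone quantity to select a scale recalls \cite{AS}. Moving clusters of nearly saturated constraints rigidly is an idea from \cite{Ri,MiP}. For scalar models, the rarity of such constraints was proved by other means in \cite{MiP,CP}.

Our last remark lists the facts about convexity that we use.
\begin{itemize}
\item Marginals of log-concave functions are log-concave \cite{Pr}.
\item Borell's lemma \cite{Bo}: a seminorm $q$ of a log-concave vector obeys $\PP(q>\lambda\E q)\le Ce^{-c\lambda}$.
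\item The uniform measure on a bounded convex set $K'$ obeys $\Var F\le(\diam K')^2\,\E|\partial F|^2$, where $\partial$ is the gradient \cite{PW}.
\item On such a set, the Neumann solution of $-\Delta G=F-\E F$ lies in $H^2$, and $\E|\partial^2G|^2\le\Var F$ in the Hilbert--Schmidt norm \cite[Sections 3.1--3.2]{Gr}.
\end{itemize}

The paper is organized as follows. Section~\ref{s:hom} derives Theorem~\ref{t:main} from two technical theorems: a weighted Poincar\'e inequality and a locality estimate. Section~\ref{s:tight} shows that nearly saturated constraints do not percolate. Section~\ref{s:loc} proves the locality estimate, and Sections~\ref{s:flex}--\ref{s:poi} prove the Poincar\'e inequality. Theorems~\ref{t:hive} and \ref{t:teth} are proved in Section~\ref{s:ex}.

\section{Homogenization argument}\label{s:hom}

From now on $M$ is large, and constants never depend on $M$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean structure on functions on $\T$, and $|\cdot|_q$ for the $\ell^q(\T)$-norm. The gradient in the field variables is $\partial$, and $\partial_g$ is the derivative in the direction $g$. Functions of $\phi$ are extended so as to be invariant under adding constants to $\phi$. The norm of $L^p(\PP)$ is $\|\cdot\|_p$, the uniform distribution on a cube of side $R$ is $\rho_R$, and $[x]:=1+\operatorname{dist}(0,x)$.

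Translation-invariant operators are identified with their symbols, which are indexed by $k\in\frac{2\pi}M\Z^d\cap(-\pi,\pi]^d$. Assumption~\ref{ass}(1) gives $c|k|^{2r}\le(D^*D)(k)\le C|k|^{2r}$. We let $\sC$ be the covariance of $\phi$, and note that $\E\phi=0$ by translation invariance.

Our first technical result replaces a lower bound on the conductances.

\begin{theorem}[Weighted Poincar\'e inequality]\label{t:poi}
For each $p\ge4$ there are constants $a,C$ and weights $\Xi_x=\Xi_x(\phi)\ge1$ such that, for all $x\in\T$ and $R\le M$,
\[
\|\Xi_x\|_p\le C,\qquad\|(\rho_R*\Xi(x)-a)_+\|_2\le CR^{-p},
\]
and such that
\[
\Var F(\phi)\le C\,\E\sum_x\Xi_x|J_x|^2
\]
whenever $F$ is Lipschitz on $K$ and $\partial F=D^*J$.
\end{theorem}

Taking $J$ deterministic, we get
\begin{equation}\label{e:ir}
\sC(k)\le C|k|^{-2r}.
\end{equation}

Next we introduce the blurred field. Let $b$ be a standard Brownian motion in $(\R^m)^\T$, independent of $\phi$, and put $Y_t:=\phi+b_{1/t}$. Conditioning on $Y_t$ will mean conditioning on its class modulo constants. This class has density proportional to $e^{-\Phi_t}$, where
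\[
\Phi_t(y):=-\log\int_{\tilde K}e^{-t|y-\phi|^2/2}\,d\phi,\qquad\tilde K:=K+\{\text{constants}\}.
\]
The function $\Phi_t$ is smooth and convex. We set $H_t:=\partial^2\Phi_t(Y_t)$ and $\bar H_t:=\E H_t$. The second technical result replaces an upper bound on the conductances.

\begin{theorem}[Effective conductances]\label{t:loc}
For $t\in(0,1]$ we have $H_t=D^*\sA_tD$, where the kernel $\sA_t$ is a translation-covariant function of $Y_t$. For all $p$ and $N$,
\begin{equation}\label{e:dec}
\|\sA_t(x,x+z)\|_p\le C_{p,N}\,t^{-N-1}[z]^{-N}.
\end{equation}
Moreover, there is $C_1=C_1(d)$ such that for all deterministic $\gamma$,
\begin{equation}\label{e:con}
\Bigl\|\sum_x\gamma(x)\,(\sA_t-\E\sA_t)(x,x+z)\Bigr\|_p\le C_{p,t}\,[z]^{C_1}|\gamma|.
\end{equation}
\end{theorem}

We defer the proofs and turn to some elementary properties of $\Phi_t$.

\begin{lemma}\label{l:id}
Let $0<t<s$, and let $g$ have zero spatial mean.
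\begin{enumerate}
\item $H_t=\E(H_s|Y_t)-\Cov(\partial\Phi_s(Y_s)|Y_t)$. In particular, $\bar H_t\le\bar H_s$.
\item $\E|H_tg|^2\le2t\,\langle g,(\bar H_{2t}-\bar H_t)g\rangle$.
\item $\bar H_t$ is invertible on functions of zero mean. For $f:=\bar H_tg$,
\[
\Var\bigl(\langle f,Y_t\rangle-\partial_g\Phi_t(Y_t)\bigr)=\langle f,(\sC+t^{-1}-\bar H_t^{-1})f\rangle.
\]
\item If $F$ is smooth, $F$ and $J$ grow at most polynomially, and $\partial F=D^*J$, then
\[
\Var F(Y_t)\le t^{-1}\E|\partial F(Y_t)|^2+C\,\E\sum_x\Xi_x|J_x(Y_t)|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $e^{-\Phi_t}$ is a Gaussian convolution of $e^{-\Phi_s}$. Differentiating gives $\partial\Phi_t(Y_t)=\E(\partial\Phi_s(Y_s)|Y_t)$, and differentiating again gives (1).

For (2), note that given $Y_t=y$ the field $Z:=Y_{2t}$ has density proportional to $e^{-\Phi_{2t}(z)-t|z-y|^2}$. Hence $H_tg=2t\Cov(Z,\partial_g\Phi_{2t}|Y_t)$. Taking two derivatives of the normalizing constant gives $H_t=2t-4t^2\Cov(Z|Y_t)$, so $\Cov(Z|Y_t)\le1/(2t)$. Therefore $|H_tg|^2\le2t\Var(\partial_g\Phi_{2t}|Y_t)$, and (2) follows from (1).

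Integration by parts gives $\E\,\partial_g\Phi_t=0$, $\E(\partial_g\Phi_t)^2=\langle g,\bar H_tg\rangle$ and $\E[\langle h,Y_t\rangle\partial_g\Phi_t]=\langle h,g\rangle$ for all $h$ of zero mean. This proves (3). For (4), apply the Gaussian Poincar\'e inequality given $\phi$, and apply Theorem~\ref{t:poi} to $\E(F|\phi)$.
\end{proof}

Combining (1) and (3) with \eqref{e:ir} and with \eqref{e:dec} for $t=1$, we obtain constants independent of $t\le1$ such that
\begin{equation}\label{e:two}
\bar H_t\le C\,D^*D,\qquad\bar H_t(k)\ge c|k|^{2r}\quad\text{for }|k|^{2r}\le t.
\end{equation}

For random fields on $\T$ we write $(\theta,\theta'):=M^{-d}\,\E\langle\theta,\theta'\rangle$ and $\|\theta\|_q^q:=M^{-d}\,\E|\theta|_q^q$. Put $\beta:=2r(d+2)+1$, fix $p\ge32\beta$, and use this $p$ in Theorem~\ref{t:poi}. For $2\le\ell\le M$ define
\[
\tn\theta:=\|\theta\|_2+\ell\,\|\nabla\theta\|_2+\ell^{-\beta}\|\theta\|_4 .
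\]
The next lemma says that a field which varies only on scale $\ell$ sees only the averages of a coefficient.

\begin{lemma}\label{l:av}
Let $s\le1$. For all random fields $\theta,\theta'$ and all $\ell\ge2$,
\[
|(\theta,(\sA_s-\E\sA_s)\theta')|\le C_s\,\ell^{-1/8}\,\tn\theta\,\tn{\theta'},\qquad(\theta,\Xi\theta)\le C\,\tn\theta^2 .
\]
\end{lemma}

\begin{proof}
Let $\rho:=\rho_R$ with $R:=\lceil\sqrt\ell\,\rceil$. Suppose that a scalar field $X$ obeys, for all $x$,
\begin{equation}\label{e:hyp}
\|X_x\|_p\le b,\qquad\|(|\rho*X|(x)-a)_+\|_2\le b\,\ell^{-1/8-2\beta}.
\end{equation}
For scalar $\theta,\theta'$, write
\[
(X,\theta\theta')=(\rho*X,\theta\theta')+(X,\theta\theta'-\check\rho*(\theta\theta')),
\]
where $\check\rho$ is the reflection of $\rho$. The first term is at most $a\|\theta\|_2\|\theta'\|_2+b\ell^{-1/8-2\beta}\|\theta\|_4\|\theta'\|_4$.

In the second term, the part where $|X|\le b\ell^{1/4}$ is at most
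\[
Cb\,\ell^{1/4}R\,(\|\nabla\theta\|_2\|\theta'\|_2+\|\theta\|_2\|\nabla\theta'\|_2).
\]
The remaining part of $X$ has $L^2$-norm at most $b\ell^{1/4-p/8}$, and we use H\"older's inequality with the $L^4$-norms of $\theta,\theta'$. Altogether,
\[
|(X,\theta\theta')|\le C(a+b\ell^{-1/8})\,\tn\theta\,\tn{\theta'}.
\]

Theorem~\ref{t:poi} gives \eqref{e:hyp} for $X=\Xi$ with constant $a$ and $b$. Now let $X$ be an entry of $(\sA_s-\E\sA_s)(\cdot,\cdot+z)$. The geometric mean of \eqref{e:dec} and \eqref{e:con} gives $\|X_x\|_p\le b$ and $\|\rho*X(x)\|_p\le b\ell^{-1/4}$, where $b:=C_s[z]^{-d-1}$. By Markov's inequality, \eqref{e:hyp} holds with $a:=b\ell^{-1/8}$. It remains to sum over $z$.
\end{proof}

The bound $\sC\ge\bar H_t^{-1}-t^{-1}$ from Lemma~\ref{l:id}(3) is the Cram\'er--Rao inequality. The heart of the argument is that it is nearly an equality at low frequencies.

\begin{proposition}\label{p:cov}
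For each $\eps>0$ there are $t\in(0,1]$ and $k_0>0$, independent of $M$, such that
\[
\bar H_t(k)^{-1}-t^{-1}\le\sC(k)\le(1+\eps)\bar H_t(k)^{-1},\qquad0<|k|\le k_0.
\]
\end{proposition}

\begin{proof}
Only the upper bound needs proof.

\smallskip\noindent\textsl{Step 1 (Setup).} Let $2t\le s\le1$, let $\ell:=t^{-1/(2r)}$ be large, and let $0<|k|\le1/\ell$. Let $g$ be a real function with Fourier support $\{k,-k\}$ and $\|g\|_2=1$. Then $\tn{Dg}\le C|k|^r$. Suppose that $\varepsilon\le1$ satisfies
\begin{equation}\label{e:good}
(g,(\bar H_s-\bar H_t)g)\le\varepsilon^2|k|^{2r},\qquad(1+C_s)\,\ell^{-1/8}\le\varepsilon,
\end{equation}
with $C_s$ as in Lemma~\ref{l:av}. Define
\[
w:=(H_t-\bar H_t)g,\qquad h:=(D^*D)^{-1}w,\qquad J:=Dh.
\]
These fields are centered functions of $Y_t$, and $D^*J=w$. By Lemma~\ref{l:id}(1,2),
\begin{equation}\label{e:w}
\ell^{2r}\|w\|_2^2=t^{-1}\|w\|_2^2\le2\varepsilon^2|k|^{2r}.
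\end{equation}
Plancherel's identity and the bound $\ell|q|\le1+(\ell|q|)^r$ give $\ell\|\nabla J\|_2\le C(\|J\|_2+\ell^r\|w\|_2)$.

The projection $D(D^*D)^{-1}D^*$ is bounded on $\ell^4(\T)$ uniformly in $M$. Indeed, its symbol has derivatives of order $j$ bounded by $C_j|k|^{-j}$, so Mikhlin's theorem and transference apply \cite{Gf}. Hence \eqref{e:dec} with $N=d+1$ gives $\|J\|_4\le Ct^{-d-2}|k|^r=C\ell^{\beta-1}|k|^r$. We conclude that
\begin{equation}\label{e:J}
\tn J\le C\bigl(\|J\|_2+\varepsilon|k|^r\bigr).
\end{equation}

\smallskip\noindent\textsl{Step 2 (The flux is small).} Since $\E h=0$ and $h$ is a function of $Y_t$, Lemma~\ref{l:id}(1) yields
\[
\|J\|_2^2=(h,H_tg)=(h,(H_s-\bar H_s)g)-M^{-d}\,\E\Cov(\partial_h\Phi_s,\partial_g\Phi_s|Y_t).
\]
By Lemma~\ref{l:av}, the first term on the right is at most $C\varepsilon|k|^r\tn J$.

To the second term we apply the Cauchy--Schwarz inequality. By Lemma~\ref{l:id}(1) and \eqref{e:good}, $M^{-d}\,\E\Var(\partial_g\Phi_s|Y_t)\le\varepsilon^2|k|^{2r}$. Since $H_t\ge0$, we also have
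\[
M^{-d}\,\E\Var(\partial_h\Phi_s|Y_t)\le(h,H_sh)\le(h,\bar H_sh)+\varepsilon\tn J^2\le C\tn J^2 .
\]
By \eqref{e:two}, the last constant does not depend on $s$. Thus $\|J\|_2^2\le C\varepsilon|k|^r\tn J$, and \eqref{e:J} gives $\tn J\le C\varepsilon|k|^r$.

Let $f:=\bar H_tg$. The function $F(y):=\partial_g\Phi_t(y)-\langle f,y\rangle$ has $\partial F=w=D^*J$. By Lemma~\ref{l:id}(3,4), Lemma~\ref{l:av} and \eqref{e:w},
\begin{equation}\label{e:res}
(f,(\sC+t^{-1}-\bar H_t^{-1})f)\le C\varepsilon^2|k|^{2r}\le C\varepsilon^2(f,\bar H_t^{-1}f).
\end{equation}
The last step uses \eqref{e:two}.

\smallskip\noindent\textsl{Step 3 (Choice of scales).} Fix $\varepsilon$ and put $t_0:=1$. Choose $t_{j+1}\le t_j/2$ so small that the second condition in \eqref{e:good} holds for $(s,t)=(t_j,t_{j+1})$. Let $N:=\lceil C/\varepsilon^2\rceil$ and $|k|^{2r}\le t_N$. The sequence $\operatorname{tr}\bar H_{t_j}(k)$ is non-increasing and lies in $[0,C|k|^{2r}]$. So for some $j<N$, which may depend on $k$ and $M$, the first condition in \eqref{e:good} holds for every admissible $g$. Then \eqref{e:res} gives
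\[
\sC(k)\le(1+C\varepsilon^2)\bar H_{t_{j+1}}(k)^{-1}\le(1+C\varepsilon^2)\bar H_{t_N}(k)^{-1}.
\]
The claim follows with $t:=t_N$.
\end{proof}

For $f\colon\T\to\R^m$ of zero mean, let $\hat f(k):=\sum_xe^{-ik\cdot x}f(x)$ and
\[
|f|_{-r}^2:=M^{-d}\sum_{k\ne0}|k|^{-2r}|\hat f(k)|^2,\qquad|f|_*:=M^{-d}\sum_{k\ne0}|k|^{-r}|\hat f(k)|.
\]

\begin{proposition}\label{p:clt}
Consider a sequence of tori with $M\to\infty$, and functions $f$ on them such that $|f|_{-r}\le C$, $|f|\to0$ and $|f|_*\to0$. Then for each $\lambda\in\R$,
\[
\E e^{i\lambda\langle f,\phi\rangle}-e^{-\lambda^2\langle f,\sC f\rangle/2}\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Fix $\eps$ and take $t,k_0$ from Proposition~\ref{p:cov}, with $k_0^{2r}\le t$. By \eqref{e:ir} and $|f|\to0$, we may discard the frequencies $|k|>k_0$ of $f$. Put $g:=\bar H_t^{-1}f$ and $X:=\partial_g\Phi_t(Y_t)$. Lemma~\ref{l:id}(3) and Proposition~\ref{p:cov} give
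\[
\E(\langle f,\phi\rangle-X)^2\le C\eps+4t^{-1}|f|^2 .
\]
It is therefore enough to show that $X$ is asymptotically Gaussian. Integration by parts gives
\[
\E[Xe^{i\lambda X}]=i\lambda\,\E[\langle g,H_tg\rangle e^{i\lambda X}].
\]
By \eqref{e:two}, $|Dg|\le C$ and $|Dg|_\infty\le C|f|_*\to0$. So by Theorem~\ref{t:loc} and dominated convergence,
\[
\bigl\|\langle g,(H_t-\bar H_t)g\rangle\bigr\|_2\le C_t\sum_z\min\bigl\{[z]^{C_1}|Dg|_4^2,\ [z]^{-d-1}|Dg|^2\bigr\}\longrightarrow0.
\]
Hence the characteristic function $\varphi$ of $X$ obeys $\varphi'(\lambda)=-\lambda\,\E(X^2)\varphi(\lambda)+o(1)$, locally uniformly in $\lambda$. We integrate this equation and then let $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} from Theorems~\ref{t:poi} and \ref{t:loc}]
Given $\eps$, take $t$ from Proposition~\ref{p:cov}. Let $\mathfrak a_{\eps,M}$ be the symmetric part of $\sum_z\E\sA_t(0,z)$, and let $\sQ_{\eps,M}:=D_0^T\mathfrak a_{\eps,M}D_0$. By \eqref{e:dec}, $\bar H_t(k)=\sQ_{\eps,M}(k)+O_t(|k|^{2r+1})$. After decreasing $k_0$, we thus have
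\[
|\sC(k)-\sQ_{\eps,M}(k)^{-1}|\le C\eps|k|^{-2r},\qquad0<|k|\le k_0 .
\]
Pass to a subsequence of $M_j$ along which $\sQ_{\eps,M}$ converges to some $\sQ_\eps$ for each $\eps\in\{1,\frac12,\frac13,\dots\}$. By \eqref{e:two} and homogeneity, $c|k|^{2r}\le\sQ_\eps(k)\le C|k|^{2r}$ for all $k$. By the last display, the forms $\sQ_\eps$ are a Cauchy family as $\eps\downarrow0$. Their limit $\sQ$ has the form required in the theorem, and
\begin{equation}\label{e:lim}
\lim_{k_0\downarrow0}\ \limsup_{j\to\infty}\ \sup_{0<|k|\le k_0}|k|^{2r}\,|\sC(k)-\sQ(k)^{-1}|=0 .
\end{equation}

For (1), take $f:=N^{-d/2}D^*[h(\cdot/N)]$ on a torus with $M\ge CN$. Then $|f|_{-r}\le C$, $|f|\le CN^{-r}$ and $|f|_*\le CN^{-d/2}$. For each $N$, choose $M=M_j$ so large that the law and the variance of $\langle f,\phi\rangle$ are close to those under $\mu$. This is possible by the moment bounds in Lemma~\ref{l:mom}. Proposition~\ref{p:clt} now gives the Gaussian limit, and \eqref{e:ir} and \eqref{e:lim} identify its variance.

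The limiting variances determine $D_0\sQ^{-1}D_0^T$. They thus determine $\sQ$, because $D_0(k)$ is injective for $k\ne0$. So $\sQ$ depends only on $\mu$, and \eqref{e:lim} holds along the whole sequence $M_j$. Part (2) follows by applying Proposition~\ref{p:clt} to $M^{-r-d/2}f(\cdot/M)$, with its mean removed.
\end{proof}

\section{Tight constraints}\label{s:tight}

Let $B_R(x)$ be the cube of radius $R$ centered at $x$, and let $B_R:=B_R(0)$. Fix $R_0\ge1$ so that $D\phi(x)$ depends only on $\phi$ in the \emph{stencil} $B_{R_0}(x)$, and so that $\nabla^r\phi(x)$ is a linear function of $D\phi$ in $B_{R_0}(x)$. The \emph{slack} at $x$ is $\operatorname{dist}(\eta_x,\R^n\smallsetminus\OO)$.

By Assumption~\ref{ass}(3), there is a vector $\lambda_0\in\R^n$ such that
\begin{equation}\label{e:coer}
|w|\le C+\lambda_0\cdot w,\qquad w\in\OO.
\end{equation}
Since $\sum_x\eta_x=M^du$, the set $K$ is indeed bounded.

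\begin{lemma}\label{l:mom}
We have $\PP(|\eta_x|>\lambda)\le Ce^{-c\lambda}$. Moreover, for all $F\subset\T$ and all small $\eps$,
\begin{equation}\label{e:pei}
\PP(\text{the slack is less than $\eps$ at every $x\in F$})\le(C\eps)^{c|F|}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{e:coer}, the identity $\E\eta_x=u$ and Borell's lemma.

For $\theta\in[0,\infty)^\T$, define $K(\theta)$ like $K$, but with $\OO$ replaced at $x$ by its $\theta_x$-neighborhood. The function $\vol K(\theta)$ is log-concave and translation-invariant. It therefore does not decrease when $\theta$ is replaced by its spatial average $\bar\theta$. As $u\in\OO$, we have $K(\bar\theta)\subset(1+C\bar\theta)K$. Hence
\begin{equation}\label{e:rel}
\vol K(\theta)\le e^{C\sum_x\theta_x}\vol K .
\end{equation}

By Assumption~\ref{ass}(2), there is a linear map $w\mapsto\psi_w$ from $\R^n$ to functions supported in a fixed cube such that $D\psi_w(0)=w$. Choose $F'\subset F$ with $|F'|\ge c|F|$ so that the translates of this cube, enlarged by $R_0$, to the points of $F'$ are disjoint. Let $\theta$ be a large constant on these translates and zero elsewhere. Let $w_x$, $x\in F'$, be independent and uniform in the unit ball, and set $\psi:=\sum_{x\in F'}\psi_{w_x}(\cdot-x)$. Then $K+\psi\subset K(\theta)$ modulo constants.

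Fix $\phi'\in K(\theta)$. The inner $\eps$-layer of a convex set has volume at most $C\eps$ in any unit ball. So the probability that $\phi'-\psi$ lies in the event in \eqref{e:pei} is at most $(C\eps)^{|F'|}$. Integrating over $\phi'$ and using \eqref{e:rel} proves the claim.
\end{proof}

Call $x$ \emph{tight} if its slack is less than $\delta$. The \emph{clusters} of a set of sites are its components when sites within $\ell^\infty$-distance $4R_0$ are declared adjacent. A \emph{chain} is a self-avoiding sequence of adjacent sites. Using \eqref{e:pei} and a union bound, we fix $\delta$ so small that
\begin{equation}\label{e:chain}
\PP(\text{some chain of $j$ sites from $x$ has at least $j/2$ tight sites})\le e^{-j},\qquad j\ge1.
\end{equation}

Let $\Pi_zh$ be the polynomial of degree less than $r$ whose differences of order less than $r$ agree with those of $h$ at $z$. Summation along paths gives the following \emph{Taylor estimate}. If $\Lambda\subset\Z^d$ is connected and contains $z$, then on $\Lambda$ the function $h-\Pi_zh$ is linear in $\nabla^rh|_\Lambda$, with coefficients at most $C|\Lambda|^r$.

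Given $\BB\subset\T$, we define the \emph{rigid modification} $\RR_\BB h$ of a function $h$. Suppose first that all clusters of $\BB$ have diameter at most $M/10$, so that they lift to $\Z^d$. On the union of the stencils of a cluster, replace $h$ by $\Pi_zh$, where $z$ is the lexicographically first site of that cluster. Elsewhere leave $h$ unchanged. If some cluster is larger, let $\RR_\BB h$ be the spatial mean of $h$. In both cases,
\begin{equation}\label{e:rig}
D\RR_\BB h=0\ \text{ on }\BB,\qquad h-\RR_\BB h=\sE_\BB Dh,
\end{equation}
for a translation-covariant kernel $\sE_\BB$. In the first case, $\sE_\BB(x,z)$ vanishes unless $x$ is in a stencil of some cluster and $|x-z|\le CR$, where $R$ is one plus the diameter of that cluster. It is then at most $CR^C$. In the second case we take $\sE_\BB:=(D^*D)^{-1}D^*$, which is at most $CM^C$.

\section{Effective conductances}\label{s:loc}

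Here we prove Theorem~\ref{t:loc}. Only the proof of \eqref{e:con} uses Theorem~\ref{t:poi}, and the later sections do not depend on this one.

Put $\xi:=\sqrt t\,(Y_t-\phi)$, which is a standard Gaussian field independent of $\phi$. An \emph{observable} is a smooth function $f(\eta,\xi)$ whose derivatives grow at most polynomially. We write $\langle f\rangle:=\E(f|Y_t)$. As a function of $y=Y_t$, this is the average of $f$ over $\phi\in\tilde K$ with weight $e^{-t|y-\phi|^2/2}$.

We say that $f$ is \emph{localized at $x$} if, for all $j\ge0$, $p$ and $N$,
\[
\|\partial_{z_1}\cdots\partial_{z_j}f\|_p\le C_{j,p,N}\prod_i[z_i-x]^{-N}
\]
uniformly in $M$ and $t\le1$. Here $\partial_z$ is the derivative in any component of $\eta_z$ or $\xi_z$.

Fix a function $\chi\colon\R^n\to[0,1]$ with bounded derivatives of all orders, equal to $0$ where the slack is at most $\delta/2$ and to $1$ where it is at least $\delta$.

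\begin{lemma}\label{l:flux}
There are observables $\sff_z$, localized at $z$, and first-order differential operators $\mathsf d_z$ such that $\partial_h\Phi_t=\sum_zDh(z)\cdot\langle\sff_z\rangle$ and, for every observable $f$,
\begin{equation}\label{e:der}
\partial_h\langle f\rangle=\sum_zDh(z)\cdot\bigl(\langle\mathsf d_zf\rangle-\Cov(f,\sff_z|Y_t)\bigr).
\end{equation}
If $f$ is localized at $x$, then so is $[z-x]^N\mathsf d_zf$, for each $N$ and uniformly in $z$.
\end{lemma}

\begin{proof}
Given $\eta$, let $\BB$ contain each site $x$ independently with probability $1-\chi(\eta_x)$. Let $\sE=\sE(\eta)$ be the mean of $\sE_\BB$. It is a polynomial in the variables $\chi(\eta_x)$, and $\BB$ consists of tight sites.

Let $R_x$ be one plus the largest diameter of a cluster of tight sites within distance $R_0$ of $x$. If some cluster of tight sites anywhere in $\T$ has diameter above $M/10$, set $R_x:=M$ instead. By \eqref{e:chain}, $R_x$ has an exponential tail. Each derivative of $\sE(x,z)$ in variables $\eta_{z_i}$ is bounded by $CR_x^C$. It vanishes unless $z$ and all $z_i$ are within distance $CR_x$ of $x$.

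Consider the vector field $U:=h-\sE Dh$ on $\tilde K$. By \eqref{e:rig}, $DU(x)=0$ whenever the slack at $x$ is at most $\delta/2$. So $U$ is tangent to the boundary of $\tilde K$, and the divergence theorem gives
\[
\partial_h\int_{\tilde K}fe^{-|\xi|^2/2}d\phi=\int_{\tilde K}\bigl(h\cdot\partial_y+U\cdot\partial_\phi+\operatorname{div}U\bigr)\bigl(fe^{-|\xi|^2/2}\bigr)\,d\phi .
\]
The derivation $h\cdot\partial_y+U\cdot\partial_\phi$ sends $\eta$ to $Dh-D\sE Dh$ and sends $\xi$ to $\sqrt t\,\sE Dh$. It thus has the form $\sum_zDh(z)\cdot\mathsf d_z$. Put
\[
\sff_z:=\sum_x\bigl(\partial_{\phi(x)}+\sqrt t\,\xi_x\bigr)^T\sE(x,z).
\]
Then the integrand on the right equals $\sum_zDh(z)\cdot(\mathsf d_zf-f\sff_z)e^{-|\xi|^2/2}$. Both identities follow. The localization properties follow from the bounds on $\sE$.
\end{proof}

The next lemma is an Agmon estimate in a metric that collapses the tight constraints.

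\begin{lemma}\label{l:agm}
If $f$ and $f'$ are localized at $x$ and $x'$, then
\[
\|\Cov(f,f'|Y_t)\|_p\le C_{p,N}\,t^{-N-1}[x-x']^{-N}.
\]
\end{lemma}

\begin{proof}
Take $x=0$. Join any two sites of the stencil of $z$ by an edge of length $\chi(\eta_z)^2$, and let $\varrho_v$ be the resulting distance from $0$ to $v$. A shortest path may be chosen to use each stencil at most once, and $|\nabla\chi^2|^2\le C\chi^2$. Hence $\varrho_v$ is a Lipschitz function of $\phi$ with $|\partial\varrho_v|^2\le C\varrho_v$. Also $\varrho_v\le C[v]$, and \eqref{e:chain} gives $\PP(\varrho_v<c[v])\le Ce^{-c[v]}$.

Put $\zeta_v:=(1+\varrho_v/A)^N$ with $A:=C_N/t$. For $C_N$ large we have $|\partial\zeta_v|^2\le\frac t2\zeta_v^2$. Furthermore,
\begin{equation}\label{e:zeta}
\zeta_v\le C[v]^N,\qquad\|\zeta_v^{-1}\|_q\le C_q\,t^{-N}[v]^{-N}\quad\text{for all }q.
\end{equation}

Let $\Psi\ge0$ be a smooth convex function with bounded Hessian that vanishes exactly on $\overline\OO$. Fix $y$, and let $E_j$ be the expectation for the density proportional to $\exp(-j\sum_z\Psi(\eta_z)-t|y-\phi|^2/2)$. The Helffer--Sj\"ostrand formula \cite{HS} states that the covariance of $f$ and $f'$ under $E_j$ equals $E_j\langle U,\partial f'\rangle$. Here $U$ is the unique $H^1$ vector field such that, for all $H^1$ vector fields $U'$,
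\[
E_j\Bigl[\sum_v\partial U_v\cdot\partial U'_v+t\langle U,U'\rangle+j\sum_zDU(z)\cdot\Psi''(\eta_z)DU'(z)\Bigr]=E_j\langle\partial f,U'\rangle .
\]
Take $U':=\zeta^2U$. If $\Psi''(\eta_z)\ne0$, then $\zeta$ is constant on the stencil of $z$. So the last sum on the left is non-negative. The first sum is at least $-\sum_v|\partial\zeta_v|^2|U_v|^2\ge-\frac t2|\zeta U|^2$. It follows that $E_j|\zeta U|^2\le4t^{-2}E_j|\zeta\,\partial f|^2$. Letting $j\to\infty$, we obtain
\[
|\Cov(f,f'|Y_t)|\le2t^{-1}\bigl\langle|\zeta\,\partial f|^2\bigr\rangle^{1/2}\bigl\langle|\zeta^{-1}\partial f'|^2\bigr\rangle^{1/2}.
\]
The claim follows from \eqref{e:zeta}, H\"older's inequality and the localization of $f$ and $f'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
By Lemma~\ref{l:flux}, $H_t=D^*\sA_tD$ with
\[
\sA_t(x,z):=\langle\mathsf d_z\sff_x\rangle-\langle\sff_x\otimes\sff_z\rangle+\langle\sff_x\rangle\otimes\langle\sff_z\rangle .
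\]
Lemmas~\ref{l:flux} and \ref{l:agm} give \eqref{e:dec}.

The entries of $\sA_t(x,x+z)$ are polynomials in conditional expectations of observables localized at $x$. The constants in the localization grow polynomially in $z$, and we need only a fixed decay exponent. So \eqref{e:der} and Lemma~\ref{l:agm} show that the gradient of each entry equals $D^*J^x$, where
\[
\|J^x_v\|_q\le C_{q,t}\,[z]^{C_1}[v-x]^{-d-1}\quad\text{for all }q.
\]
Let $F$ be an entry of the sum in \eqref{e:con}, and let $J:=\sum_x\gamma(x)J^x$. Since $\Xi\ge1$, Lemma~\ref{l:id}(4) applied to $F^q$ gives
\[
\E F^{2q}\le(\E F^q)^2+C_{q,t}\,\E\Bigl[F^{2q-2}\sum_v\Xi_v|J_v|^2\Bigr].
\]
We may assume that $p\ge4$ is a power of two, and we use the weights of Theorem~\ref{t:poi} for this $p$. As $\E F=0$, induction over $q=1,2,4,\dots,p/2$ gives $\|F\|_p^2\le C_{p,t}\sum_v\|J_v\|_{2p}^2$. Young's inequality then yields \eqref{e:con}.
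\end{proof}

\section{Flexible boxes}\label{s:flex}

To prove Theorem~\ref{t:poi}, we need to know that a typical configuration can be deformed locally until it touches a prescribed wall. We first do this for configurations close to the flat one. We then show that most configurations can be flattened.

The \emph{slice} in $S\subset\T$ through a configuration $X_0\in\tilde K$ is the set of configurations in $\tilde K$ that agree with $X_0$ off $S$. The conditional law of $\phi$, given its differences off $S$, is uniform on a slice. The sum of $\lambda_0\cdot\eta_y$ over those $y$ whose stencil meets $S$ does not depend on the values of the field in $S$. By \eqref{e:coer}, if this sum is at most $\Lambda$ and $S$ has diameter $R\le M/3$, then
\begin{equation}\label{e:diam}
\diam(\text{slice})\le C(1+R)^C(1+\Lambda).
\end{equation}

Fix cutoff functions $0\le\zeta_j\le1$ that equal $1$ on $B_{0.7\cdot2^j}$, vanish off $B_{0.9\cdot2^j}$, and obey $|\nabla^i\zeta_j|\le C2^{-ij}$ for $i\le r$. Let $h$ be a function whose differences of order less than $r$ vanish at the origin. For large $j$, the product rule gives
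\begin{equation}\label{e:cut}
|D(\zeta_jh)-\zeta_jDh|\le CA_j1_{\mathcal A_j},\qquad A_j:=2^{-j}\max_{B_{2^{j+1}}}|\nabla^{r-1}h|,
\end{equation}
where $\mathcal A_j:=B_{0.95\cdot2^j}\smallsetminus B_{0.6\cdot2^j}$. These annuli are disjoint.

Given $L_0$ and $\eps_0$, call a site $x$ \emph{flat} if $|\eta_y-u|<\eps_0$ for all $y\in B_{2L_0}(x)$.

\begin{lemma}\label{l:wall}
There are $L_0\ge R_0$, $\eps_0>0$, $q$ and $c>0$ with the following property. Let $x$ be flat in $X_0$, and let $K'$ be the slice in $B_{L_0}(x)$ through $X_0$. Then $\partial K'$ contains sets $\Gamma_1,\dots,\Gamma_q$, on which $\eta_x\in\partial\OO$, such that:
\begin{enumerate}
\item the cone over each $\Gamma_i$ with apex $X_0$ has volume at least $c$;
\item $\sum_i|\nu_i\cdot v|\ge c|v|$ for all $v\in\R^n$, whenever each $\nu_i$ is a unit normal to $\OO$ at a point of $\eta_x(\Gamma_i)$;
\item if $\OO$ is a polyhedron, each of its facets contains one of the sets $\eta_x(\Gamma_i)$.
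\end{enumerate}
\end{lemma}

\begin{proof}
Take $x=0$. The set $\overline\OO$ is the intersection of its supporting half-spaces at smooth boundary points, and it contains no line. We can therefore choose finitely many smooth boundary points whose normals span $\R^n$. For a polyhedron, take one in the relative interior of each facet.

Let $w$ be one of these points and $\nu$ its outer normal. We claim that there is a finitely supported $\psi$ such that $u+D\psi(y)\in\OO$ for all $y\ne0$, while $u+D\psi(0)$ lies on $\partial\OO$ and is arbitrarily close to $w$.

Let $w':=w-\eps(w-u)\in\OO$. Choose a polynomial $\pi$ of degree at most $r$ with $D\pi\equiv w'-u$ and $\Pi_0\pi=0$. Put $\psi':=N^{-1}\sum_{j=N+1}^{2N}\zeta_j\pi$. By \eqref{e:cut}, the values of $u+D\psi'$ are within $C/N$ of the segment $[u,w']$, so they lie in $\OO$ for large $N$. They equal $w'$ on a large cube.

Next let $\psi'':=D^*(\nu\delta_0)$, which is non-zero by Assumption~\ref{ass}(2). Then $\nu\cdot D\psi''(y)=\langle\psi''(\cdot-y),\psi''\rangle$ has a strict positive maximum at $y=0$. The tangent cone of $\OO$ at $w$ is a half-space. So for small $\eps$, as $\lambda$ increases from zero, the values of $u+D(\psi'+\lambda\psi'')$ first reach $\partial\OO$ at some $\lambda=O(\eps)$, and only at $y=0$. This proves the claim.

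Let $\psi_1,\dots,\psi_q$ be the resulting functions, and choose $L_0$ so that they are supported in $B_{L_0}$. For small $\eps_0$, every ray from $X_0$ whose direction is close to $\psi_i$ leaves $K'$ through the constraint at $0$, with $\eta_0$ close to the $i$-th chosen point. Let $\Gamma_i$ be the set of these exit points. Then (1) and (3) are clear. Claim (2) holds because all normals near a smooth boundary point are close to the normal at that point.
\end{proof}

Let $A\ge1$, let $I$ be a large even integer, and put $L:=2^I$. We call the origin \emph{good}, and by translation any other site, if the following conditions hold.
\begin{enumerate}
\item[(G1)] Every cluster of tight sites that meets $B_L$ has diameter at most $I^2$.
\item[(G2)] On $B_{3L}$, the slack is at least $e^{-I^2}$ and $|\eta|\le I^2$.
\item[(G3)] $\sum_{j=I/2}^IA_j\le AI$, where $A_j$ is as in \eqref{e:cut} with $h:=\phi-\Pi_0\phi$.
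\end{enumerate}
Let $G_x$ be the event that $x$ is good. It depends only on $\eta$ in $B_{4L}(x)$.

\begin{lemma}\label{l:flex}
Let $I\ge I_0(A)$. If a slice in $B_L(x)$ meets $G_x$, then its diameter is at most $C$, and $x$ is flat on a fraction at least $c$ of its volume. The constants depend on $A$ and $I$.
\end{lemma}

\begin{proof}
Take $x=0$ and $\phi\in G_0$. The bound on the diameter follows from (G2) and \eqref{e:diam}. It is enough to find $\psi$ supported in $B_L$ such that $\eta+D\psi\in\overline\OO$ everywhere and $\eta+D\psi=u$ on $B_{2L_0}$. Indeed, the origin is then flat on the image of the slice under a homothety with center $\phi+\psi$ and a fixed small ratio.

Let $h:=\phi-\Pi_0\phi$, so that $Dh=\eta-u$ on $B_{2L}$. Let $\BB$ be the union of the clusters of tight sites that meet $\mathcal A_I$. For numbers $0<\lambda_I\le\dots\le\lambda_{I/2}\le1$, put
\[
\psi:=-\lambda_I\,\RR_\BB(\zeta_Ih)-\sum_{j=I/2}^{I-1}(\lambda_j-\lambda_{j+1})\,\zeta_jh .
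\]

Outside $B_{L/2}$, only the first term contributes to $D\psi$. There are three cases.
\begin{itemize}
\item If $y\in\BB$, then $D\psi(y)=0$.
\item If $y$ is tight but not in $\BB$, then $D\psi(y)=-\lambda_I\zeta_I(y)(\eta_y-u)$, which moves $\eta_y$ toward $u$.
\item If $y$ is not tight, we use the bound $|D\psi(y)|\le\lambda_II^C$, which follows from (G1), (G2), \eqref{e:rig} and \eqref{e:cut}.
\end{itemize}
So all these constraints are respected if $\lambda_I:=I^{-C'}$ with $C'$ large.

On $B_{2^j}\smallsetminus B_{2^{j-1}}$ with $I/2\le j<I$, we have
\[
\eta+D\psi=(1-\lambda)\eta+\lambda u+O\bigl((\lambda_j-\lambda_{j+1})A_j\bigr)
\]
for some $\lambda\in[\lambda_{j+1},\lambda_j]$. By convexity, the main term has slack at least $c\lambda_{j+1}$. We may thus take
\[
\lambda_j:=\min\Bigl\{1,\ \lambda_{j+1}\Bigl(1+\frac{c'}{1+A_j}\Bigr)\Bigr\}.
\]
By (G3) and Jensen's inequality, the product of the factors $1+c'/(1+A_j)$ is at least $e^{cI/A}$. This exceeds $I^{C'}$ for large $I$. Hence $\lambda_{I/2}=1$, and $\eta+D\psi=u$ on $B_{2^{I/2-1}}\supset B_{2L_0}$.
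\end{proof}

When $\OO$ is unbounded, we must also show that large values of $\eta$ do not percolate.

\begin{lemma}\label{l:exp}
We have $\E\exp(c\sum_{x\in F}|\eta_x|)\le C^{|F|}$ for all $F\subset\T$.
\end{lemma}

\begin{proof}
We may assume that $\OO=\bigcap_i\{l_i>0\}$, where the affine functions $l_i$ correspond to the facets. The discrete Morrey inequality bounds $A_j$ by a constant times the $L^{2d}$-average of $|\nabla^r\phi|$ over $B_{2^{j+1}}$. So $\E A_j\le C$ by Lemma~\ref{l:mom}. Together with Lemma~\ref{l:mom} and \eqref{e:chain}, this lets us fix $A$ and $I$ with $\PP(G_x)\ge\frac12$.

By Lemma~\ref{l:flex}, $x$ is flat with probability at least $c$. Lemma~\ref{l:wall}(1,3) and \eqref{e:diam} then give $\PP(l_i(\eta_x)<\eps)\ge c\eps$ for small $\eps$.

The function $P(\theta):=\PP(l_i(\eta_x)\ge\theta_x\text{ for all }x)$ is log-concave in $\theta\ge0$, and $P(0)=1$. For distinct $x$, the functions $l_i(\eta_x)$ have pairwise linearly independent linear parts. Inclusion--exclusion therefore gives $P(\eps\theta)\le1-c\eps\sum_x\theta_x+O_{M,\theta}(\eps^2)$. Thus
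\[
P(\theta)\le\limsup_{\eps\downarrow0}P(\eps\theta)^{1/\eps}\le e^{-c\sum_x\theta_x}.
\]
Writing $e^{cl/2}=1+\int_0^l\frac c2e^{c\theta/2}d\theta$ and expanding the product, we get $\E\exp(\frac c2\sum_{x\in F}l_i(\eta_x))\le2^{|F|}$. Since $\OO$ contains no line, $|w|\le C+C\sum_il_i(w)$ on $\OO$. H\"older's inequality completes the proof.
\end{proof}

Partition $\T$, in product fashion, into \emph{cells} with side lengths in $[L,2L)$. A cell is \emph{bad} if some site within distance $L$ of it is not good.

\begin{lemma}\label{l:cell}
For each $\eps>0$ there are $A$ and $I\ge I_0(A)$ such that any $N$ distinct cells are all bad with probability at most $\eps^N$.
\end{lemma}

\begin{proof}
Within distance $6L$ of a bad cell there is a witness of one of four types:
\begin{itemize}
\item a chain of $cI^2$ tight sites;
\item a site with slack below $e^{-I^2}$;
\item a site with $|\eta|>I^2$;
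\item for some $j\in[I/2,I]$, the $R_0$-neighborhood of an axis-by-axis lattice path of length at most $C2^j$, on which $\sum|\eta-u|\ge cA2^j$.
\end{itemize}
The last type arises when $A_j>A$. Among $N$ bad cells we can find $cN$ that are far enough apart to have disjoint witnesses, and whose witnesses are all of one type. We apply \eqref{e:pei} to the first two types, and Lemma~\ref{l:exp} to the last two with $A$ large. A union bound over the cells and witnesses gives the estimate $C^N(CL^Ce^{-cI^2})^{cN}$. This is at most $\eps^N$ for large $I$.
\end{proof}

\section{Weighted Poincar\'e inequality}\label{s:poi}

Let $F$ be Lipschitz on $K$. Let $U:=\partial G$, where $G$ is the Neumann solution of $-\Delta G=F-\E F$ on $K$. With $\mathcal E_x:=\E|\partial U(x)|^2$, we have
\begin{equation}\label{e:neu}
\Var F=\E\langle\partial F,U\rangle,\qquad\sum_x\mathcal E_x\le\Var F.
\end{equation}
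At almost every point of $\partial K$ the normal is unique, and $U$ is orthogonal to it. At such a point,
\begin{equation}\label{e:tan}
\nu\cdot DU(y)=0\quad\text{whenever }\eta_y\in\partial\OO\text{ and $\nu$ is normal to $\OO$ at }\eta_y.
\end{equation}
By Fubini's theorem, $U$ is in $H^1$ on almost every slice, and its trace there satisfies \eqref{e:tan}. Our task is to bound $DU$ in terms of the energies $\mathcal E_x$.

We use two consequences of the divergence theorem. Let $K'\subset\R^N$ be convex with diameter at most $\Lambda$ and outer normal $\bn$. Let $X_0\in K'$, and let $\avg$ denote the average over $K'$. For $f\in H^1(K')$,
\begin{equation}\label{e:tr}
\frac1{\vol K'}\int_{\partial K'}|f|\,(X-X_0)\cdot\bn\le\avg\bigl(N|f|+\Lambda|\partial f|\bigr).
\end{equation}
If $W\in H^1(K';\R^N)$ obeys $|W\cdot\bn|\le|f|\,(X-X_0)\cdot\bn$ on $\partial K'$, then
\begin{equation}\label{e:mean}
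|\avg W|\le\Lambda\avg\bigl(N|f|+\Lambda|\partial f|+\sqrt N|\partial W|\bigr).
\end{equation}
For \eqref{e:tr}, integrate the divergence of $|f|(X-X_0)$. For \eqref{e:mean}, integrate the divergence of $\langle e,X-X_0\rangle W$ for a unit vector $e$.

Below, $A$ and $I$ are as in Lemma~\ref{l:cell}, with $\eps$ to be chosen. Constants may depend on them unless we say otherwise.

\begin{lemma}\label{l:good}
We have $\E[1_{G_x}|DU(x)|^2]\le C\sum_{y\in B_{R_0}(x)}\mathcal E_y$.
\end{lemma}

\begin{proof}
Put $g:=DU(x)$. Consider a slice $K'$ as in Lemma~\ref{l:wall}, and let $\bar g:=\avg g$. Its diameter is bounded by \eqref{e:diam}. On $\Gamma_i$ we have $|\nu\cdot\bar g|\le|g-\bar g|$ by \eqref{e:tan}. The measure $(X-X_0)\cdot\bn\,dS$ gives $\Gamma_i$ mass at least $c$, by Lemma~\ref{l:wall}(1). So Lemma~\ref{l:wall}(2), the bound \eqref{e:tr} for $g-\bar g$, and the Poincar\'e inequality give $\avg|g|^2\le C\avg|\partial g|^2$. Averaging over slices,
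\[
\E\bigl[1_{\{x\text{ flat}\}}|g|^2\bigr]\le C\,\E|\partial g|^2 .
\]
On a slice in $B_L(x)$ that meets $G_x$, Lemma~\ref{l:flex} and the Poincar\'e inequality give
\[
\avg|g|^2\le C\avg\bigl(1_{\{x\text{ flat}\}}|g|^2+|\partial g|^2\bigr).
\]
The claim follows by averaging again.
\end{proof}

Two cells are \emph{$*$-adjacent} if they touch, possibly only at a corner. Let $\CC_x$ consist of the cell of $x$ and all $*$-connected components of bad cells that contain this cell or are $*$-adjacent to it.

\begin{lemma}\label{l:hole}
For every $*$-connected set $\CC$ of cells with $|\CC|<M/(100L)$,
\[
\E\bigl[1_{\{\CC_x=\CC\}}|DU(x)|^2\bigr]\le C|\CC|^C\sum_{y\colon|y-x|\le C|\CC|}\mathcal E_y .
\]
\end{lemma}

\begin{proof}
Lift $\CC$ to $\Z^d$. Let $S$ be the union of the cells that cannot be joined to infinity by a nearest-neighbor path of cells avoiding $\CC$. Let $\Sigma$ be the union of the remaining cells that are $*$-adjacent to $\CC$. Kesten's lemma \cite[Lemma 2.23]{Ke} states that this exterior boundary of a finite $*$-connected set is nearest-neighbor connected. It contains the layer $S'$ of sites outside $S$ within distance $2R_0$ of $S$. On the event $E:=\{\CC_x=\CC\}$, all sites within distance $L$ of $\Sigma$ are good.

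Write $P$ for any quantity bounded by $C|\CC|^C$. Fix $z\in\Sigma$, and put
\[
h:=U-\Pi_zU,\qquad W:=h|_S,\qquad f:=h|_{S'}.
\]
Let $\mathcal E$ be the sum in the statement. The Taylor estimate on $\Sigma$ and Lemma~\ref{l:good} give
\begin{equation}\label{e:f}
\E[1_E|f|^2]\le P\mathcal E,\qquad\E|\partial W|^2+\E|\partial f|^2\le P\mathcal E .
\end{equation}

Consider a slice $K'$ in $S$ that contains a point $X_0\in E$. To bound its diameter, we evaluate the sum in \eqref{e:diam} with the values of $X_0$ on $S$ replaced by $\Pi_zX_0$. Condition (G2) and the Taylor estimate on $\Sigma$ give $\diam K'\le P$.

At almost every point $X\in\partial K'$, the normal $\bn$ is a positive multiple of the restriction of $D^*(\nu\delta_y)$ to $S$. Here $y$ is a site with $\eta_y\in\partial\OO$, and $\nu$ is a unit outer normal at $\eta_y$. Since $Dh=DU$, identity \eqref{e:tan} gives $\nu\cdot D(1_Sh)(y)=-\nu\cdot D(1_{S'}h)(y)$. If the stencil of $y$ lies in $S$, this means that $W\cdot\bn=0$. Otherwise $y$ is good in $X_0$, and (G2) gives $\nu\cdot D(X-X_0)(y)\ge e^{-I^2}$. In both cases,
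\[
|W\cdot\bn|\le C|f|\,(X-X_0)\cdot\bn .
\]
By \eqref{e:mean} and the Poincar\'e inequality,
\[
|\avg W|^2\le P\,|\avg f|^2+P\avg(|\partial W|^2+|\partial f|^2).
\]
Multiply this by $\avg1_E$. On both sides, the Poincar\'e inequality lets us replace the averages of $W$ and $f$ by their pointwise values on $E$. We obtain
\[
\avg(1_E|W|^2)\le P\avg\bigl(1_E|f|^2+|\partial W|^2+|\partial f|^2\bigr).
\]
Finally, $|DU(x)|=|Dh(x)|\le C(|W|+|f|)$. Averaging over slices and using \eqref{e:f} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:poi}]
Choose $\kappa=\kappa(d)\ge1$ so that at most $e^{(\kappa-1)N}$ $*$-connected sets of $N$ cells contain a given cell. Put $\Xi_x:=e^{\kappa|\CC_x|}$.

We apply \eqref{e:mean} to $K$ itself with $f=0$. Since $\diam K\le M^C$, this gives $\E|U|^2\le M^C\sum_y\mathcal E_y$. We use this bound when $|\CC_x|\ge M/(100L)$, in which case $\Xi_x\ge e^{cM}$. In all other cases we use Lemma~\ref{l:hole}. Summing over $\CC$ and $x$ and recalling \eqref{e:neu}, we get
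\[
\E\sum_x\Xi_x^{-1}|DU(x)|^2\le C\sum_y\mathcal E_y\le C\Var F .
\]
If $\partial F=D^*J$, then $\Var F=\E\langle J,DU\rangle$. The Cauchy--Schwarz inequality now gives the variance bound.

It remains to estimate the weights. Choose $\eps$ in Lemma~\ref{l:cell} small in terms of $d$ and $p$. Then $\|\Xi_x\|_p\le C$.

At most $3^d$ bad components contribute to each $\CC_x$. So for a cube $B$ of side $R$,
\[
\sum_{x\in B}\Xi_x\le C\Bigl(R^d+\sum_\DD w(\DD)\Bigr),\qquad w(\DD):=e^{\kappa'|\DD|},
\]
where $\kappa':=3^d\kappa+1$ and $\DD$ runs over the bad components within distance $4L$ of $B$. For small $\eps$, the probability that some such $\DD$ has $w(\DD)>R$ is at most $CR^{-4p}$.

Distinct components are disjoint. Expanding the product and applying Lemma~\ref{l:cell}, we therefore get
\[
\E\exp\Bigl(R^{-1}\sum_{\DD\colon w(\DD)\le R}w(\DD)\Bigr)\le\prod_{\DD'}\bigl(1+2R^{-1}w(\DD')\eps^{|\DD'|}\bigr)\le e^{CR^{d-1}},
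\]
where $\DD'$ runs over all $*$-connected sets of cells within distance $4L$ of $B$. Since $d\ge2$, it follows that $\PP(\rho_R*\Xi(x)>a)\le CR^{-4p}$ for a suitable constant $a$. H\"older's inequality gives $\|(\rho_R*\Xi(x)-a)_+\|_2\le CR^{-p}$.
\end{proof}

\section{Hives and tethered surfaces}\label{s:ex}

\begin{proof}[Proof of Theorem~\ref{t:hive}]
Let $\tau_i$ be the shift by $e_i$. Then $\nabla_3=-\tau_3(\nabla_1+\tau_1\nabla_2)$. So $\nabla_1^2$ and $\nabla_2^2$ are finite combinations of translates of components of $D$. A symmetric bilinear form on $\R^2$ may take arbitrary values on the pairs $(e_1,e_2)$, $(e_2,e_3)$ and $(e_3,e_1)$. Hence Assumption~\ref{ass} holds.

Let $f:=M^{-1}\sum_ic_i(\delta_{x_i}-M^{-2})$ be a finite sum. Then $|f|_{-2}\le C$, $|f|\le C/M$ and $|f|_*\le CM^{-1}\log M$. Proposition~\ref{p:clt}, \eqref{e:ir} and \eqref{e:lim} give convergence of the finite-dimensional distributions. By \eqref{e:ir} we also have, for $x\ne y$,
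\[
\E|\phi(x)-\phi(y)|^2\le C|x-y|^2\log\frac{2M}{|x-y|}.
\]
Borell's lemma extends this bound to all moments, and Kolmogorov's criterion gives tightness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:teth}]
The law of $\phi$ is invariant under the action of $O(m)$ on its values and under the symmetries of the lattice. By \eqref{e:lim}, the matrix-valued quadratic form $\sQ$ has the same invariances. This forces $\sQ(k)=\kappa|k|^2\mathrm{Id}$.

For $d=2$, \eqref{e:ir} and \eqref{e:lim} give
\[
\Cov\phi(0)=M^{-2}\sum_{k\ne0}\sC(k)=\Bigl(\frac1{2\pi\kappa}\,\mathrm{Id}+o(1)\Bigr)\log M .
\]
For each $v\in\R^m$, the function $f:=v\,(\delta_0-M^{-2})/\sqrt{\log M}$ satisfies the hypotheses of Proposition~\ref{p:clt}. This gives the Gaussian limit.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACDS} S.~Andres, A.~Chiarini, J.-D.~Deuschel and M.~Slowik (2018). Quenched invariance principle for random walks with time-dependent ergodic degenerate weights. \textit{Ann. Probab.} \textbf{46}, 302--336.
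\bibitem{AT} S.~Andres and P.A.~Taylor (2021). Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model. arXiv:1907.05311.
\bibitem{AS} S.N.~Armstrong and C.K.~Smart (2016). Quantitative stochastic homogenization of convex integral functionals. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{49}, 423--481.
\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier (2024). Stochastic dynamics and the Polchinski equation: an introduction. \textit{Probab. Surveys} \textbf{21}, 200--290.
\bibitem{B} M.~Biskup (2018). An invariance principle for one-dimensional random walks among dynamical random conductances. arXiv:1809.05401.
\bibitem{BR} M.~Biskup and P.-F.~Rodriguez (2018). Limit theory for random walks in degenerate time-dependent random environments. \textit{J. Funct. Anal.} \textbf{274}, 985--1046.
\bibitem{Bo} C.~Borell (1974). Convex measures on locally convex spaces. \textit{Ark. Mat.} \textbf{12}, 239--252.
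\bibitem{BCS} S.~Buchholz, C.~Cotar and F.~Schweiger (2026). Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526.
\bibitem{CP} O.~Cohen-Alloro and R.~Peled (2020). Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. \textit{Ann. Appl. Probab.} \textbf{30}, 2439--2464.
\bibitem{Da} P.~Dario (2023). Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. arXiv:2302.00547.
\bibitem{DS} J.-D.~Deuschel and M.~Slowik (2016). Invariance principle for the one-dimensional dynamic random conductance model under moment conditions. arXiv:1604.03826.
\bibitem{El} R.~Eldan (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \textit{Geom. Funct. Anal.} \textbf{23}, 532--569.
\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn (2001). Equilibrium fluctuations for $\nabla\varphi$ interface model. \textit{Ann. Probab.} \textbf{29}, 1138--1172.
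\bibitem{Gf} L.~Grafakos (2014). \textit{Classical Fourier Analysis}, third edition. Springer.
\bibitem{Gr} P.~Grisvard (1985). \textit{Elliptic Problems in Nonsmooth Domains}. Pitman.
\bibitem{HS} B.~Helffer and J.~Sj\"ostrand (1994). On the correlation for Kac-like models in the convex case. \textit{J. Stat. Phys.} \textbf{74}, 349--409.
\bibitem{KKN} Y.~Kantor, M.~Kardar and D.R.~Nelson (1986). Statistical mechanics of tethered surfaces. \textit{Phys. Rev. Lett.} \textbf{57}, 791--794.
\bibitem{Ke} H.~Kesten (1986). Aspects of first passage percolation. \textit{Lecture Notes in Math.} \textbf{1180}, 125--264.
\bibitem{KT} A.~Knutson and T.~Tao (1999). The honeycomb model of $GL_n(\mathbb C)$ tensor products I. \textit{J. Amer. Math. Soc.} \textbf{12}, 1055--1090.
\bibitem{MaP} A.~Magazinov and R.~Peled (2022). Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \textit{Ann. Probab.} \textbf{50}, 735--770.
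\bibitem{MiP} P.~Mi\l o\'s and R.~Peled (2015). Delocalization of two-dimensional random surfaces with hard-core constraints. \textit{Commun. Math. Phys.} \textbf{340}, 1--46.
\bibitem{NS} A.~Naddaf and T.~Spencer (1997). On homogenization and scaling limit of some gradient perturbations of a massless free field. \textit{Commun. Math. Phys.} \textbf{183}, 55--84.
\bibitem{N} H.~Narayanan (2020). Random discrete concave functions on an equilateral lattice with periodic Hessians. Preprint.
\bibitem{NSh} H.~Narayanan and S.~Sheffield (2024). Large deviations for random hives and the spectrum of the sum of two random matrices. \textit{Ann. Probab.} \textbf{52}.
\bibitem{NST} H.~Narayanan, S.~Sheffield and T.~Tao (2024). Sums of GUE matrices and concentration of hives from correlation decay of eigengaps. \textit{Probab. Theory Rel. Fields} \textbf{190}.
\bibitem{OAI} OpenAI (2026). Uniform real Lipschitz surfaces on the triangular lattice. Preprint, github.com/openai/math.
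\bibitem{PW} L.E.~Payne and H.F.~Weinberger (1960). An optimal Poincar\'e inequality for convex domains. \textit{Arch. Rational Mech. Anal.} \textbf{5}, 286--292.
\bibitem{Pr} A.~Pr\'ekopa (1973). On logarithmic concave measures and functions. \textit{Acta Sci. Math. (Szeged)} \textbf{34}, 335--343.
\bibitem{Ri} T.~Richthammer (2007). Translation-invariance of two-dimensional Gibbsian point processes. \textit{Commun. Math. Phys.} \textbf{274}, 81--122.
\bibitem{Se} M.~Sellke (2024). Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737.
\bibitem{Sh} S.~Sheffield (2005). Random surfaces. \textit{Ast\'erisque} \textbf{304}.
\bibitem{Th} E.~Thoma (2023). Thermodynamic and scaling limits of the non-Gaussian membrane model. \textit{Ann. Probab.} \textbf{51}.
\end{thebibliography}
\end{document}
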